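\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sL}{\mathsf{L}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}

\title{Periodicity of tropical signs and degree sequences of cluster iteration maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the signs of the $c$-vectors are eventually periodic along the mutation sequence of any mutation-periodic quiver, and more generally along any iterated mutation loop. Thus every mutation loop has a power which is sign-stable on a given cluster cone. It follows that the degrees of the iterates of the associated $Y$-map, the Poisson map which extends the reduced symplectic map, obey linear recurrences with constant coefficients. This is the property conjectured by Bellon and Viallet, and it holds for every period and every number of nodes. The recurrences can be found by an algorithm.
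\end{abstract}

\noindent{\it MSC 2020:} 13F60; 14E07, 37J70, 39A36.\\
{\it Keywords:} cluster algebras, periodic quivers, sign stability, degree growth, algebraic entropy.

\section{Introduction}

A quiver which returns to itself after a sequence of mutations defines a birational map, its cluster iteration map \cite{FM}. This map descends to a symplectic map, as shown by Fordy and Hone \cite{FH} for period 1 and by Cruz and Sousa-Dias \cite{CS} for every period. The same mutations act on the $Y$-variables and define a Poisson map, the \emph{$Y$-map}. In suitable monomial coordinates the symplectic map is the restriction of the $Y$-map to an invariant subtorus, and the two coincide when the matrix of the quiver is nonsingular.

The usual measure of the complexity of such maps, and the usual test for their integrability, is the growth of the degrees of the iterates. Bellon and Viallet \cite{BV} conjectured that the degree sequence of a birational map has a rational generating function. This holds on surfaces, by work of Diller and Favre \cite{DF}. In higher dimension it fails even for monomial maps \cite{HP}, and the growth rate can be transcendental \cite{BDJK}. For quivers of period 1, Fordy and Hone \cite{FH} proposed to compute the growth from tropical recurrences. These are piecewise linear, and the difficulty is to know which linear piece is used at each step.

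Ishibashi and Kano \cite{IK1} isolated this difficulty in the notion of \emph{sign stability}, modelled on train track splittings for pseudo-Anosov maps. A mutation loop is sign-stable on a set of tropical points if all their orbits end up using one and the same linear piece. Under this hypothesis they related the algebraic entropy to the spectral radius of an integer matrix. The hypothesis has been verified for some quivers of period 1 \cite{IK1}, for pseudo-Anosov mapping classes under suitable conditions \cite{IK2}, and for Donaldson--Thomas transformations of acyclic quivers of infinite type \cite{IK3}. A related stabilization problem, for generic rather than periodic mutation sequences, is studied in \cite{GN,BN}. To our knowledge no such result was available for a general loop.

Our main result, Theorem~\ref{main}, says that \emph{the signs of the $c$-vectors along any iterated mutation loop are eventually periodic}. No assumption is made on the quiver or on the loop. From it we deduce Theorem~\ref{degrees}: the $c$-vectors, the $g$-vectors, the degrees of the $F$-polynomials and the degrees of the components of the iterated $Y$-map all have rational generating functions, which can be computed. In particular the degree of the $n$-th iterate has exact order $n^e\lambda^n$, with $e$ an integer and $\lambda$ an algebraic unit. This includes the case $\lambda=1$ of zero entropy.

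The proof combines two consequences of known properties of $F$-polynomials. A $c$-vector can change sign from one period to the next only when it is small, and the iterates of the tropical map are convex. What has to be excluded is an orbit whose signs keep changing, with longer and longer pauses. We show that such an orbit would repeat a finite pattern of sign changes, and that comparing three copies of the pattern contradicts convexity.

Section~\ref{sec2} recalls the notions from cluster algebra theory that we use. In Section~\ref{sec3} we introduce the tropical iteration map and prove the two properties just mentioned. Section~\ref{sec4} contains the proof of Theorem~\ref{main}. The last section treats degree sequences and ends with examples.

\section{Mutation loops and tropical signs}\label{sec2}

A quiver with $N$ nodes, without loops or 2-cycles, is identified with a skew-symmetric integer matrix $B=[b_{ij}]$. We write $[x]_+=\max(x,0)$, applied entrywise to vectors, and $\mathbf e_1,\dots,\mathbf e_N$ for the standard basis. The mutation $\mu_k$ changes the signs of row $k$ and column $k$ of $B$, and replaces each other entry by $b_{ij}+[-b_{ik}]_+b_{kj}+b_{ik}[b_{kj}]_+$. It acts on cluster variables $u_i$ and on $Y$-variables $y_i$ by
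\begin{gather*}
u_k'u_k=\prod_i u_i^{[b_{ik}]_+}+\prod_i u_i^{[-b_{ik}]_+},\qquad u'_j=u_j,\\
y_k'=y_k^{-1},\qquad y_j'=y_j\,y_k^{[b_{kj}]_+}(1+y_k)^{-b_{kj}}\qquad (j\neq k).
\end{gather*}
The monomial map $y_j=\prod_i u_i^{b_{ij}}$ intertwines the two rules.

\begin{definition}
A \emph{mutation loop} for $B$ is a sequence $\gamma=(k_1,\dots,k_\ell)$ such that $\mu_{k_\ell}\circ\cdots\circ\mu_{k_1}(B)=B$. Consecutive indices may be equal.
\end{definition}

If $B$ has period $m$ in the sense of \cite{FM}, with iteration map $\varphi$, then the sequence $1,2,\dots,N,1,2,\dots$ of length $\ell=\operatorname{lcm}(m,N)$ is a mutation loop, and it acts as $\varphi^{\ell/m}$. In the same way, any mutation sequence which restores $B$ up to a permutation gives a mutation loop after finitely many repetitions.

We fix a loop $\gamma$ and extend it by $k_{t+\ell}=k_t$. Step $t$ is the mutation at $k_t$, and it leads from seed $t-1$ to seed $t$. Seed $t$ has a matrix $B_t$ and $Y$-variables $y_{j;t}$. Relative to seed $0$ it also has $c$-vectors $c_{j;t}$, $g$-vectors $g_{j;t}$ and $F$-polynomials $F_{j;t}\in\Zb[y_1,\dots,y_N]$, with $c_{j;0}=g_{j;0}=\mathbf e_j$ and $F_{j;0}=1$. We use the following known facts, in which the index $t$ is omitted.

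\begin{enumerate}
\item[(A)] The $k$-th $Y$-variable is $y^{c_k}\prod_iF_i^{b_{ik}}$, and mutation at $k$ gives
\begin{equation}\label{Frec}
F_k'F_k=y^{[c_k]_+}\prod_iF_i^{[b_{ik}]_+}+y^{[-c_k]_+}\prod_iF_i^{[-b_{ik}]_+}.
\end{equation}
See \cite{FZ}.
\item[(B)] Each $F_j$ has nonnegative coefficients \cite{LS}. It has constant term $1$, and one of its monomials, $y^{f_j}$, is divisible by all the others. Each $c$-vector is nonzero, and its entries are all $\geq0$ or all $\leq0$ \cite{DWZ}.
\item[(C)] Mutation at $k$ gives $g_k'=-g_k+\sum_i[-\eps b_{ik}]_+g_i$, where $\eps$ is the sign of $c_k$. For each $k$, the $k$-th entries of $g_1,\dots,g_N$ are all $\geq0$ or all $\leq0$ \cite{DWZ,NZ}.
\item[(D)] Let $v=-\mathbf e_k+\sum_j[-b_{kj}]_+\mathbf e_j$, where $[b_{ij}]$ is here the \emph{initial} matrix. Then the maximum of $-\langle d,v\rangle$ over the monomials $y^d$ of $F_j$ is the $k$-th entry of $[-g_j]_+$. This is \cite[Conjecture 6.10]{FZ}, proved in \cite[Section 9]{DWZ}.
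\end{enumerate}

\begin{definition}
For $n\geq0$ and $1\leq j\leq\ell$, let $c(n,j)$ be the $c$-vector which is mutated at step $n\ell+j$, and let $\eps_{n,j}$ be its sign. The word $\eps_n=(\eps_{n,1},\dots,\eps_{n,\ell})$ is the \emph{tropical sign} of the $n$-th period.
\end{definition}

\begin{example}
Let $N=2$ and $\gamma=(1,2)$. For $b_{12}=1$ the signs of the successive steps repeat the word $+++--$, so $\eps_n$ has period 5. For $b_{12}=-2$ they are $+,+,-,-,-,\dots$, and $\eps_n$ is constant only from $n=1$ on. So both a period and a preperiod have to be allowed.
\end{example}

\section{The tropical iteration map}\label{sec3}

Let $V=\Rb^N\times\Rb^N$, with points $\xi=(w,a)$. To step $t$, with $k=k_t$ and $[b_{ij}]=B_{t-1}$, we attach the piecewise linear bijection of $V$ given, for $j\neq k$, by
\begin{equation}\label{trop}
\begin{aligned}
w_k'&=-w_k,& w_j'&=w_j+[b_{kj}]_+w_k+b_{kj}[-w_k]_+,\\
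a_j'&=a_j,& a_k'&=-a_k+\sum_i[-b_{ik}]_+a_i+[-w_k]_+ .
\end{aligned}
\end{equation}
Its linear pieces on $\{\pm w_k\geq0\}$ are denoted by $\Lambda_t^\pm\in GL_{2N}(\Zb)$. The composition $\Phi$ of steps $1,\dots,\ell$ is the \emph{tropical iteration map}. For $\eps\in\{+,-\}^\ell$ put
\[
R(\eps)=\Lambda_\ell^{\eps_\ell}\cdots\Lambda_1^{\eps_1},\qquad
e_j(\eps)=w_{k_j}\circ\Lambda_{j-1}^{\eps_{j-1}}\cdots\Lambda_1^{\eps_1}.
\]
For the tropical signs $\eps_n$ of the periods we set
\[
R_n=R(\eps_n),\qquad M_n=R_{n-1}\cdots R_0 .
\]
Linear forms are written as row vectors, and a $c$-vector $c$ is identified with the form $\langle c,w\rangle$.

Let $\iota_t(a)=(-B_t^Ta,a)$ and $\iota=\iota_0$. For a linear map $X$ of $V$ we write $X\succeq0$ if $X(w,a)=\iota(X'w)$ for some matrix $X'$ with nonnegative entries. A sum of such maps bounds each of its terms in norm, up to a constant depending only on $B$.

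\begin{proposition}\label{basic}
One has $\Phi^n=M_n$ on $\{w>0\}$ and $c(n,j)=e_j(\eps_n)M_n$. Moreover:
\begin{enumerate}
\item[i)] $M_{n+1}=R_nM_n=M_nL_n$, where $L_n$ is again one of the finitely many matrices $R(\eps)$.
\item[ii)] There is a computable constant $C$ such that the ratio of the norms of $c(n+1,j)$ and $c(n,j)$ lies in $[1/C,C]$, and $\|c(n,j)\|\leq C$ whenever $\eps_{n+1,j}\neq\eps_{n,j}$.
\item[iii)] For all $x,u,v\geq0$ with $u+v-x\geq0$,
\begin{equation}\label{convex}
M_{u+v-x}-M_uM_x^{-1}M_v\succeq0 .
\end{equation}
\end{enumerate}
\end{proposition}

We first prove two lemmas. For $s\leq t$ let $\Phi_{s,t}$ be the composition of steps $s+1,\dots,t$, and let $\Phi_{t,s}$ be its inverse.

\begin{lemma}\label{lemF}
For any $s$ and $t$ there is a linear map $M(s,t)$ such that
\[
\Phi_{s,t}(w,a)=M(s,t)(w,a)+\iota_t(\theta(w)),\qquad \theta_i(w)=\max_d\,(-\langle d,w\rangle),
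\]
where $y^d$ runs over the monomials of the $i$-th $F$-polynomial of seed $t$ relative to seed $s$.
\end{lemma}

\begin{proof}
Put $z=w+B^Ta$, where $B$ is the matrix of the current seed. Substituting \eqref{trop} gives $z_k'=-z_k$ and $z_j'=z_j+[b_{kj}]_+z_k$. So $z$ always depends linearly on the initial point. Since the image of $\iota_t$ is $\{z=0\}$, it suffices to show that $a-\theta$ does too.

Give the $Y$-variables of seed $s$ the values $\exp(-rw_j)$, and take $\lim r^{-1}\log$ as $r\to\infty$. By positivity the $F$-polynomials become the $\theta_i$, and the $Y$-variables of the current seed become the current values of $-w_j$. By (A), equation \eqref{Frec} becomes
\[
\theta_k'=-\theta_k+\sum_i[-b_{ik}]_+\theta_i+[-w_k]_++(\text{a linear form in the initial point}).
\]
Comparison with \eqref{trop} proves the claim for $s\leq t$ by induction. The inverse of a step is given by \eqref{trop} for the mutated matrix, except that the current value of $z_k$ is added to the formula for $a_k'$. This term is linear, so the same induction applies for $s>t$.
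\end{proof}

By (B), $\theta$ vanishes on $\{w\geq0\}$. By (A), the $w$-coordinates of $\Phi_{s,t}$ are given there by the $c$-vectors. Hence for $s\leq t$ the matrix $M(s,t)$ is the product of the pieces $\Lambda^\pm$ selected by the signs of the $c$-vectors relative to seed $s$. In particular $M(0,n\ell)=M_n$.

\begin{lemma}\label{lemL}
For $s<t$ one has $M(s,t)=M(s+1,t)\Lambda_{s+1}^{\eta}$ for some sign $\eta$.
\end{lemma}

\begin{proof}
Write $k=k_{s+1}$, $\Lambda^\pm=\Lambda^\pm_{s+1}$ and $M'=M(s+1,t)$. Take the function $\theta$ and the $g$-vectors of seed $t$ relative to seed $s+1$, and let $g\in\Zb^N$ list the $k$-th entries of these $g$-vectors.

The $w$-part of the cone $\Lambda^+\{w\geq0\}$ is generated by the $\mathbf e_j$ with $j\neq k$ and by the vector $v$ of (D). The map $\Phi_{s+1,t}$ is linear on this cone, hence so is $\theta$. As $\theta(\mathbf e_j)=0$ and $\theta(v)=[-g]_+$, we get
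\[
M(s,t)\xi=M'\Lambda^+\xi+w_k\,\iota_t([-g]_+).
\]
From \eqref{trop} we have $(\Lambda^--\Lambda^+)\xi=-w_k\,\iota_{s+1}(\mathbf e_k)$. On $\{z=0\}$ the piece of sign $\eps$ of a step in direction $i$ acts by $a_i'=-a_i+\sum_j[-\eps b_{ji}]_+a_j$. This is the recursion in (C), so $M'\iota_{s+1}(\mathbf e_k)=\iota_t(g)$. By (C) again, either $g\geq0$, and then $\eta=+$, or $g\leq0$, and then $\eta=-$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{basic}]
The first assertion was noted above. By periodicity $M(\ell,\ell+t)=M(0,t)$. Applying Lemma~\ref{lemL} $\ell$ times gives
\[
M(0,\ell+t)=M(0,t)\,\Lambda_\ell^{\eta_\ell}\cdots\Lambda_1^{\eta_1}
\]
for some signs $\eta_i$. This proves i) and the first part of ii).

It also shows that $c(n+1,j)$ is obtained from $c(n,j)$ by $\ell$ multiplications on the right by matrices $\Lambda^\pm$. Each multiplication changes only one entry. Each intermediate vector is a $c$-vector relative to some seed, so its entries have one sign. If this sign changes, the vector has a single nonzero entry, which is $\pm1$ because the vector is a row of a unimodular matrix. This proves the second part of ii).

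For iii), Lemma~\ref{lemF} gives $\Phi^{u-x}(w,a)=X(w,a)+\iota(\theta(w))$, with $X$ linear and each $\theta_i$ convex. This map equals $M_uM_x^{-1}$ on the open set $M_x\{w>0\}$. Therefore $M_uM_x^{-1}(w,a)=X(w,a)+\iota(\theta^0(w))$, where $\theta^0$ is linear and agrees with $\theta$ on an open set. By convexity $\theta\geq\theta^0$ everywhere. Evaluating at the points of $M_v\{w>0\}$ gives \eqref{convex}.
\end{proof}

\section{Eventual periodicity of tropical signs}\label{sec4}

\begin{theorem}\label{main}
For every skew-symmetric integer matrix $B$ and every mutation loop $\gamma$ for $B$, there are $n_0\geq0$ and $p\geq1$ such that $\eps_{n+p}=\eps_n$ for all $n\geq n_0$.
\end{theorem}

We argue by induction on the set of positions at which the signs are allowed to vary. For $J\subset\{1,\dots,\ell\}$ and a sign word $\eps$, let $W(J,\eps)$ be the rational span of the forms $e_j(\eps)R(\eps)^i$ with $j\in J$ and $i\geq0$. These forms depend only on $w$, so the exponents $i<N$ suffice. The annihilator in $V$ of a space of forms $W$ is denoted by $W^\perp$.

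\begin{lemma}\label{lemW}
If $\eps$ and $\eps'$ agree outside $J$, then $W(J,\eps)=W(J,\eps')$. The maps $R(\eps)$ and $R(\eps')$ preserve $W(J,\eps)^\perp$ and coincide on it.
\end{lemma}

\begin{proof}
The rows of $\Lambda_j^+-\Lambda_j^-$ are multiples of $w_{k_j}$. By telescoping, the rows of $R(\eps')-R(\eps)$ and the forms $e_i(\eps')-e_i(\eps)$ are combinations of the $e_j(\eps)$ with $j\in J$. So $W(J,\eps)$ is stable under $R(\eps')$ and contains $e_j(\eps')$ for $j\in J$. The lemma follows by symmetry.
\end{proof}

\begin{lemma}\label{lemsmall}
Let $I$ be an interval of at most $D$ periods, and let $J$ be the set of $j$ for which $\eps_{n,j}$ is not constant on $I$. For $n\in I$, the map $\lambda\mapsto\lambda M_n$ on $W(J,\eps_n)$ belongs to a finite set which depends only on $B$, $\gamma$ and $D$.
\end{lemma}

\begin{proof}
By Proposition~\ref{basic} we have $e_j(\eps_n)R_n^iM_n=c(n,j)L_n^i$, and this integer vector is bounded for $j\in J$ and $i<N$.
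\end{proof}

Call $n$ a \emph{$p$-defect} of an interval $I$ if $n,n+p\in I$ and $\eps_{n+p}\neq\eps_n$. An interval has at most $q$ times as many $qp$-defects as $p$-defects.

\begin{proposition}\label{induct}
For every $J\subset\{1,\dots,\ell\}$ there are $p$ and $E$ with the following property. Every finite interval on which the signs $\eps_{n,j}$ with $j\notin J$ are constant has at most $E$ $p$-defects.
\end{proposition}

\begin{proof}
The case $J=\emptyset$ is trivial. Suppose that the statement fails for $J$ and holds for its proper subsets. We may take common constants $p_0$ and $E_0$ for these subsets.

For each $\nu$ choose an interval $I_\nu$ as in the statement with more than $\nu\cdot\nu!$ defects for the period $\nu!$. Then
\begin{equation}\label{many}
\text{for each fixed $p'$, the number of $p'$-defects of $I_\nu$ tends to infinity.}
\end{equation}
We pass to subsequences of $\nu$ without changing notation. In particular we assume that the signs outside $J$ are the same for all $\nu$. By Lemma~\ref{lemW}, the space $W=W(J,\eps_n)$ is then the same for all $\nu$ and all $n\in I_\nu$.

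\medskip
\noindent\emph{Step 1. The orbit is rarely small.}
Let $\bar\xi_n$ be the class of $M_n((1,\dots,1),0)$ in $V/W^\perp$. It lies in a fixed lattice. We claim that
\begin{equation}\label{rare}
\text{for each $D$, the number of $n\in I_\nu$ with $\|\bar\xi_n\|\leq D$ is bounded in $\nu$.}
\end{equation}
Replace each step $j\notin J$ of $\Phi$ by its linear piece of the prescribed sign, and call the resulting bijection $\Psi$. By Lemma~\ref{lemW}, $\Psi(\xi+\zeta)=\Psi(\xi)+R_n\zeta$ for $\zeta\in W^\perp$ and $n\in I_\nu$. So $\Psi$ induces a bijection of $V/W^\perp$. Inside $I_\nu$ it sends $\bar\xi_n$ to $\bar\xi_{n+1}$, and $\bar\xi_n$ determines $\eps_n$.

A lattice point which is not periodic for $\Psi$ occurs at most once in each $I_\nu$. A periodic one occurs in only finitely many $I_\nu$, by \eqref{many}. This proves \eqref{rare}.

\medskip
\noindent\emph{Step 2. Events.}
Let $q$ be a common multiple of the orders of all roots of unity of degree at most $2N$ over $\mathbb Q$, and put $p=qp_0$. From now on time is counted in blocks, block $t$ consisting of the periods $pt,\dots,pt+p-1$. Put $\sM_t=M_{pt}$, and define $\sR_t$ and $\sL_t$ by
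\[
\sM_{t+1}=\sR_t\sM_t=\sM_t\sL_t .
\]
These two matrices take finitely many values.

Call $t$ an \emph{event} if blocks $t-1$ and $t$ lie in $I_\nu$ and have different signs. By \eqref{many} the number of events tends to infinity. For an event $t$, let $J_t$ be the set of $j$ for which $\eps_{n,j}$ is not constant on these two blocks, and let $W_t=W(J_t,\eps_{pt})$. The \emph{type} of the event consists of the signs of the two blocks, the matrix $\sL_t$, and the map $\lambda\mapsto\lambda\sM_t$ on $W_t$. By Lemma~\ref{lemsmall} there are finitely many types.

Put $n_1=qE_0+1$. For any $n_1$ consecutive events,
\begin{equation}\label{span}
\bigcup J_t=J\qquad\text{and}\qquad\sum W_t=W .
\end{equation}
Indeed, the interval covered by these events has at least $n_1$ $p$-defects, and on it only the signs in $\bigcup J_t$ vary. So the first equality follows from the induction hypothesis. The second follows by adding one event at a time, using Lemma~\ref{lemW} and the identity $W(J',\eps)+W(J'',\eps)=W(J'\cup J'',\eps)$.

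For $h\in\Zb$ let $P^t(h)=\sR_t^{h-t}\sM_t$. This is the continuation of the orbit with the signs of block $t$, and it changes with $t$ only at events. At an event,
\begin{equation}\label{kink}
P^t(t+h)-P^{t-1}(t+h)=(\sR_t^h-\sR_{t-1}^h)\sM_t .
\end{equation}
By Lemma~\ref{lemW} the rows of $\sR_t^h-\sR_{t-1}^h$ lie in $W_t$. Hence \eqref{kink} depends only on $h$ and on the type. The same is true of $\lambda P^t(t+h)$ for $\lambda\in W_t$.

\medskip
\noindent\emph{Step 3. A repeated pattern.}
Record for each event its type and the \emph{gap} to the next event, regarded as a point of the compact space $\mathbb N\cup\{\infty\}$. Consider the bi-infinite sequences each of whose finite segments is a limit of segments recorded in $I_\nu$, along some subsequence. They form a nonempty compact shift-invariant set. Let $\Sigma$ be a minimal nonempty closed invariant subset. Every orbit in $\Sigma$ visits every nonempty open subset of $\Sigma$ infinitely often.

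In a sequence of $\Sigma$, call \emph{transition} a maximal run of events joined by finite gaps. A transition has fewer than $n_1$ events. Otherwise a run of $n_1$ events with finite gaps would recur infinitely often, and the intervals $I_\nu$ would contain arbitrarily many copies of it. By \eqref{span} and Lemma~\ref{lemsmall}, this contradicts \eqref{rare}.

Among the segments of length $3n_1$ of sequences in $\Sigma$, choose one with as many finite gaps as possible. Prescribing its types and its finite gaps is an open condition, and by maximality this condition forces the other gaps to be infinite. So the segment recurs exactly. The part between its first and last infinite gaps has more than $n_1$ events, so it consists of $r\geq2$ complete transitions. We call it the \emph{pattern}.

Taking two disjoint copies, we find consecutive transitions $A_1,\dots,A_{o+r}$, with $o\geq r$, such that $A_1,\dots,A_r$ and $A_{o+1},\dots,A_{o+r}$ are both the pattern. Along a subsequence this configuration occurs in $I_\nu$. The types and the finite gaps do not depend on $\nu$, and the gaps before and after each transition tend to infinity.

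Let $t_i$ be the time in $I_\nu$ of the first event of $A_i$. Let $P_i$ be the continuation $P^t$ in the gap after $A_i$, and $P_0$ the one in the gap before $A_1$. Let $U_i$ be the sum of the spaces $W_t$ over the events of $A_i$. By \eqref{span}, $U_1+\dots+U_r=W$. By Step 2 there are functions $K_i$ and $\rho_{i,\lambda}$, depending only on the types and gaps in $A_i$, such that
\begin{equation}\label{spline}
P_i(h)-P_{i-1}(h)=K_i(h-t_i),\qquad \lambda P_i(h)=\rho_{i,\lambda}(h-t_i)\quad(\lambda\in U_i).
\end{equation}
Fix $h$ larger than the duration of $A_i$ and take $\nu$ large. Then $K_i(h)=\sM_{t_i+h}-\sM_{t_i}\sM_{t_i-h}^{-1}\sM_{t_i}$. By \eqref{convex},
\begin{equation}\label{positive}
K_i(h)\succeq0\quad\text{for all large $h$.}
\end{equation}

\medskip
\noindent\emph{Step 4. Polynomial growth on $W$.}
In a gap of unbounded length the signs which vary form a proper subset of $J$, by Lemma~\ref{lemsmall} and \eqref{rare}. Such a gap has at most $E_0$ $p_0$-defects. Being $p$-periodic, it has none when $\nu$ is large. So its matrix $\sR_t$ is the $q$-th power of a matrix in $GL_{2N}(\Zb)$, and the only root of unity among its eigenvalues can be $1$. The functions $K_i$ and $\rho_{i,\lambda}$ take rational values and are combinations of terms $h^e\mu^h$, where $\mu$ is an eigenvalue of one of these matrices.

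Let $i\leq r$ and $\lambda\in U_i$. Comparing $A_i$ with its copy $A_{o+i}$ in \eqref{spline} gives
\begin{equation}\label{return}
\rho_{i,\lambda}(h)-\lambda K_i(h)=\rho_{i,\lambda}(h+\tau_i)+\sum_{i<j<o+i}\lambda K_j(h+\tau_j),
\end{equation}
where $\tau_j=t_{o+i}-t_j$. The left side does not depend on $\nu$, whereas the $\tau_j$ and the differences $\tau_j-\tau_{j+1}$ tend to infinity.

Suppose that some $\mu$ with $|\mu|>1$ occurs in one of the functions on the right, and let $e$ be the largest exponent with which it does. The coefficient of $h^e\mu^h$ on the right is $\sum_j\alpha_j\mu^{\tau_j}$, with fixed $\alpha_j$ not all zero. This is unbounded, a contradiction. So no such $\mu$ occurs in these functions, nor therefore in $\lambda K_i$.

The numbers $\mu$ which do occur form a Galois-stable set of nonzero algebraic integers in the closed unit disc. By Kronecker's theorem they are roots of unity, so they equal $1$. Thus all the functions in \eqref{return} are polynomials. Every transition of the pattern appears in \eqref{return}, so $\lambda K_j$ is a polynomial for all $j\leq r$ and $\lambda\in W$.

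Let $d$ be the largest degree of the polynomials $\rho_{i,\lambda}$ and $\lambda K_j$, for $i,j\leq r$ and $\lambda\in U_i$. Let $T=\max_{1\leq i<r}(t_{i+1}-t_i)$. Then $T\to\infty$, and we may assume that the maximum is attained at a fixed index $i_0$. For $i\leq r$ and $\lambda\in U_i$, \eqref{spline} gives
\begin{equation}\label{formula}
\lambda P_{i_0}(h)=\rho_{i,\lambda}(h-t_i)+\sum_{i<j\leq i_0}\lambda K_j(h-t_j)-\sum_{i_0<j\leq i}\lambda K_j(h-t_j).
\end{equation}
Let $G$ be the set of times in the gap after $A_{i_0}$. It has length $T-O(1)$. For $h\in G$ we have $P_{i_0}(h)=\sM_h$, and all the arguments in \eqref{formula} are $O(T)$. Note that $d\geq1$, since otherwise $\bar\xi_{ph}$ would be bounded on $G$, against \eqref{rare}.

\medskip
\noindent\emph{Step 5. Three copies of the pattern.}
Fix one index $\nu_0$ of the subsequence. Let $v$ be an event of the first copy of the pattern in $I_\nu$. Let $x$ and $u$ be the corresponding events of the first and second copies in $I_{\nu_0}$. Define
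\[
\tilde v=v+u-x,\qquad \tilde{\sM}_v=\sM_u\sM_x^{-1}\sM_v,\qquad \tilde P^v(h)=\sR_v^{h-\tilde v}\tilde{\sM}_v .
\]
The three events have the same type. Hence $\sM_u\sM_x^{-1}$ commutes with $\sR_v$ and fixes every form in $W_v$. It follows that
\[
\lambda\tilde{\sM}_v=\lambda\sM_v\quad(\lambda\in W_v),\qquad
\tilde{\sM}_{v'}=\sR_v^{\tilde v'-\tilde v}\,\tilde{\sM}_v,
\]
where $v'$ is the next event of the pattern.

So the continuations $\tilde P^v$ have the same jumps \eqref{kink} as the $P^v$, and the same values on $W_v$, with each event moved from $v$ to $\tilde v$. The displacement $u-x$ does not depend on $\nu$ and is constant on each transition. Therefore \eqref{formula} also holds for the continuation $\tilde P_{i_0}$ which follows $A_{i_0}$, with each $t_j$ shifted by a constant.

Now take for $v$ the last event of $A_{i_0}$, and put
\[
\sR=\sR_v,\qquad\tau=u-x,\qquad Y=\sR^{-\tau}\sM_u\sM_x^{-1}.
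\]
The matrix $Y\in GL_{2N}(\Zb)$ does not depend on $\nu$. It commutes with $\sR$, and $\tilde P_{i_0}=YP_{i_0}$. Subtracting the two versions of \eqref{formula}, we obtain for each $\lambda\in W$
\begin{equation}\label{estimate}
\lambda(Y-1)\sM_h=O(T^{d-1})\quad\text{uniformly for $h\in G$.}
\end{equation}

\medskip
\noindent\emph{Step 6. Convexity.}
Let $h$ be such that $h\pm\tau\in G$. Then $Y\sM_h=\sM_u\sM_x^{-1}\sM_{h-\tau}$ and $Y^{-1}\sM_h=\sM_x\sM_u^{-1}\sM_{h+\tau}$. By \eqref{convex},
\[
(1-Y)\sM_h\succeq0\qquad\text{and}\qquad(1-Y^{-1})\sM_h\succeq0 .
\]
The sum of these two matrices is $(Y^{-1}-1)(Y-1)\sM_h$. By Lemma~\ref{lemW}, $Y$ is the identity on $W^\perp$, so the rows of $Y^{\pm1}-1$ lie in $W$. By \eqref{estimate} the sum is $O(T^{d-1})$. Since both terms are nonnegative, the whole matrix $(Y-1)\sM_h$ is $O(T^{d-1})$.

By \eqref{formula} this matrix is a polynomial in $h\in G$ of degree at most $d$. The bound holds on an interval of length $T-O(1)$, so the $d$-th difference $(Y-1)(\sR-1)^d\sM_h$ is $O(1/T)$. It is an integer matrix, so it vanishes for large $\nu$. Hence
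\[
(Y-1)(\sR-1)^d=0 .
\]
On the other hand, \eqref{spline} in the interval $I_{\nu_0}$ gives
\[
(Y-1)\sR^{h-x}\sM_x=P_{o+i_0}(h)-P_{i_0}(h)=\sum_{i_0<j\leq o+i_0}K_j(h-t_j).
\]
The left side is a polynomial in $h$ of degree less than $d$. By \eqref{positive}, each $K_j(h)$ in the sum is $O(h^{d-1})$ as $h\to\infty$. Since $K_{o+j}=K_j$ for $j\leq r$, this holds for all $j\leq o+r$.

So all the polynomials $\lambda K_j$ in \eqref{return} have degree less than $d$. By the definition of $d$, some $\rho_{i,\lambda}$ has degree $d$, with leading coefficient $\alpha\neq0$. The coefficient of $h^{d-1}$ on the right of \eqref{return} is then $d\tau_i\alpha$ plus a constant. This is unbounded, while the left side does not depend on $\nu$. The contradiction proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{induct} with $J=\{1,\dots,\ell\}$. There are at most $E$ values of $n$ with $\eps_{n+p}\neq\eps_n$.
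\end{proof}

\begin{rem}
In the language of \cite{IK1}, the loop $\gamma^p$ is sign-stable on the interior of the positive cone of the initial seed. The same holds, with some power, for the positive cone of any seed in the mutation class: conjugate $\gamma$ by a path to that seed. It holds for the negative cones too, because $w\mapsto-w$ turns the recursion for $w$ in \eqref{trop} into the one for $-B$. The stable signs can depend on the cone. In both examples of the next section the positive and negative cones have opposite stable signs.
\end{rem}

\section{Computation of degree sequences}\label{sec5}

As in \cite{FH,IK1}, we measure the degree of a map through its components. The degree of a rational function is the larger of the degrees of its numerator and denominator, in lowest terms. Up to order, the components of the iterates of the $Y$-map are the functions $y_{j;t}$ with $t$ in an arithmetic progression.

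\begin{theorem}\label{degrees}
Let $\gamma$ be a mutation loop for $B$, and let $1\leq j\leq N$.
\begin{enumerate}
\item[i)] The sequences of vectors $c_{j;t}$, $g_{j;t}$ and $f_{j;t}$ have rational generating functions.
\item[ii)] The series $\sum_t\deg(y_{j;t})z^t$ is rational. This holds for the total degree and for the degree in any one variable.
\item[iii)] There are an integer $e\geq0$ and an algebraic unit $\lambda\geq1$ such that, for $t\geq1$, the ratio of $\max_j\deg(y_{j;t})$ to $t^e\lambda^t$ lies between two positive constants.
\item[iv)] There is an algorithm which computes the generating functions in i) and ii) from $B$ and $\gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{main}, along each residue class of $t$ modulo $p\ell$ the matrix $M(0,t)$ is eventually of the form $X\bar R^iM_{n_0}$, with $X$ fixed and $\bar R=R_{n_0+p-1}\cdots R_{n_0}$. The $c$-vectors and the $g$-vectors are linear functions of $M(0,t)$. Theorem~\ref{main} for $-B$ gives the same form for the linear map $M^-(0,t)$ which equals $\Phi_{0,t}$ on $\{w<0\}$. On this cone $\theta_j(w)=-\langle f_{j;t},w\rangle$. So by Lemma~\ref{lemF} the vectors $f_{j;t}$ are rows of $M(0,t)-M^-(0,t)$. This proves i).

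The $F$-polynomials of non-initial cluster variables are irreducible and pairwise distinct \cite{CKQ}. By (A) and (B), the two terms on the right of \eqref{Frec}, for $k=j$, are therefore the numerator and the denominator of $y_{j;t}$ in lowest terms. Their coefficients are nonnegative, so
\begin{equation}\label{degY}
\deg y_{j;t}=\deg F_{j;t}+\deg F'_{j;t},
\end{equation}
where $F'_{j;t}$ is obtained by mutating seed $t$ at $j$. Insert the pair $(j,j)$ before each step of $\gamma$. This gives a new mutation loop along which all the $F'_{j;t}$ occur. So ii) follows from i).

Let $S_t=\sum_j\deg y_{j;t}$. This sequence is eventually linear recurrent. Its characteristic roots are roots of eigenvalues of matrices in $GL_{2N}(\Zb)$, hence algebraic units. Let $\lambda$ be their largest modulus. By Pringsheim's theorem $\lambda$ is itself one of them. The sum of $S_t$ over a sufficiently long window of fixed length has exact order $t^e\lambda^t$ for some $e$. One mutation changes $S_t$ by a factor bounded above and below, and iii) follows.

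For iv) it suffices to find valid $n_0$ and $p$ in Theorem~\ref{main}, for any given loop. Run through all pairs $(n_0,p)$. A pair predicts all later signs, hence all later $c$-vectors, as finitely many sequences $\kappa\bar R^iM_{n_0}$ with $\kappa$ an integer form. At the first wrong prediction of a sign, the predicted vector is still the true $c$-vector. Its sign differs from the one $p$ periods earlier, so by Proposition~\ref{basic} it lies in a computable finite set.

Thus the pair is valid if and only if none of these sequences meets a vector of this set having the wrong sign. This is a finite number of instances of the orbit problem for rational matrices, which is decidable \cite{KL}. By Theorem~\ref{main} the search ends.
\end{proof}

\begin{rem}
If $B$ is nonsingular, the $Y$-map is the symplectic map of \cite{FH} in the coordinates given by the columns of $B$, and Theorem~\ref{degrees} applies to it. If $B$ is singular, degrees may drop on restriction to the invariant subtorus. We make no claim about the exact degrees of that restriction, nor about the denominator vectors of the cluster variables. These are governed by tropical points which need not lie in a cluster cone.
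\end{rem}

We end with two computations. In both, step $n$ replaces $u_n$ by $u_{n+N}$. We write $c_n$ for the $c$-vector mutated at that step, $c_n'$ for the corresponding vector for $-B$, and $f_n$ for the degree vector of the $F$-polynomial of $u_n$. We put $c_n=c_n'=0$ for $n\leq0$ and $\mathbf e_n=0$ for $n>N$.

\begin{example}\emph{The Somos-4 quiver.}
The recurrence is $u_{n+4}u_n=u_{n+1}u_{n+3}+u_{n+2}^2$, and the first row of $B$ is $(0,-1,2,-1)$. As long as the signs are positive,
\[
c_n+c_{n-4}=2c_{n-2}+\mathbf e_n,\qquad c_n'+c_{n-4}'=c_{n-1}'+c_{n-3}'+\mathbf e_n .
\]
The series $(1-z^2)^{-2}$ and $(1-z)^{-1}(1-z^3)^{-1}$ have nonnegative coefficients, so the signs are always positive. Then $f_{n+4}+f_n=c_n+f_{n+1}+f_{n+3}$, and the total degrees satisfy
\[
\sum_{n\geq0}|f_{n+5}|\,z^n=\frac{1+z^2}{(1-z)^2(1-z^2)(1-z^3)}=1+2z+5z^2+9z^3+\cdots
\]
By \eqref{degY} the mutated $Y$-variables have degrees of cubic growth.
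\end{example}

\begin{example}\emph{The quivers with 6 nodes of \cite{CS}.}
Rename the positive parameters $(r,t,p,s)$ of \cite{CS} as $(\alpha_1,\alpha_2,\beta,\kappa)$, and put $\alpha_{n+2}=\alpha_n$. The recurrence is
\[
u_{n+6}u_n=u_{n+1}^{\alpha_n}u_{n+3}^{\beta}u_{n+5}^{\alpha_{n+1}}+u_{n+2}^{\kappa}u_{n+4}^{\kappa}.
\]
As long as the signs are positive,
\begin{align*}
c_n+c_{n-6}&=\kappa(c_{n-2}+c_{n-4})+\mathbf e_n,\\
c_n'+c_{n-6}'&=\alpha_{n-1}c_{n-1}'+\beta c_{n-3}'+\alpha_nc_{n-5}'+\mathbf e_n .
\end{align*}
Induction gives $c_n\geq c_{n-2}\geq0$ and $c_n'\geq c_{n-1}'\geq0$, so again the signs are always positive. Hence
\[
f_{n+6}+f_n=c_n+\alpha_nf_{n+1}+\beta f_{n+3}+\alpha_{n+1}f_{n+5}.
\]
The $Y$-variable mutated at step $n$ has degree $|f_n|+|f_{n+6}|$. Along even $n$, and along odd $n$, these degrees therefore satisfy the linear recurrence with characteristic polynomial
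\[
(z^3-\kappa z^2-\kappa z+1)\Big((z^3+1)^2-z(\alpha_1+\beta z+\alpha_2z^2)(\alpha_2+\beta z+\alpha_1z^2)\Big).
\]
\end{example}

\end{document}
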